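# A STEADILY FORCED NAVIER–STOKES FLOW WITH AN UNDECIDABLE RELAMINARIZATION PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long time fate of finite disturbances of a stable steady solution of the three-dimensional Navier–Stokes equations. For every recursively enumerable set $\mathcal A$, we construct a spatially periodic steady flow and a sequence of disturbances such that the $n$-th disturbance dies out exactly when $n\in\mathcal A$. The flow and its time-independent force are trigonometric polynomials with rational coefficients, all solutions involved are global, and the outcome tolerates a fixed error in the data within their symmetry class. Hence the velocity field of a steadily driven viscous fluid can simulate any Turing machine, and no algorithm decides relaminarization. One step of the construction resembles "Invariant Energy Quadratization": a prescribed nonlinear stress is shifted by a constant and written as a sum of squares of auxiliary variables, which are realized as short waves in the fluid.

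## 1. Introduction

Many laminar flows withstand small disturbances but not large ones. A basic question of hydrodynamic stability is whether a given finite disturbance dies out, in which case the flow is said to relaminarize. The energy method of Reynolds and Orr gives a sufficient condition, and sharper ones have been found by computer search for Lyapunov functionals [4, 8]. Whether any algorithm can always give the answer is tied to a question of Moore [15], who asked in 1991 if hydrodynamics can perform computations. That question gained weight from Tao's proposal to build machines out of fluid [20].

Several kinds of computation by fluids are known. Cardona, Miranda, Peralta-Salas and Presas [3] found steady Euler flows on a Riemannian three-sphere whose particle paths simulate a universal Turing machine. Euclidean examples followed in [2], and steady Navier–Stokes examples on curved manifolds in [6]. In these works the velocity is frozen and a passive particle computes. For the evolution of the velocity itself, universality is known for the Euler equations on manifolds of high dimension [1, 21]. For steadily forced viscous flow, a chaotic invariant set was recently obtained in [22], and finite-dimensional hyperbolic dynamics were realized in the Boussinesq model in [23]. Stability of polynomial vector fields is now known to be undecidable [14, 18], but this does not cover the Navier–Stokes equations.

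The closest results appear in two recent preprints [16]. In the first, a force that is eventually stationary drives a marked particle into a target set exactly when a machine halts. In the second, halting is detected in the velocity field, but the force runs through a time-dependent stirring schedule. To our knowledge, it has remained open whether the autonomous evolution of a viscous velocity field in flat three-dimensional space can simulate every Turing machine, and whether relaminarization is decidable.

Our aim is to answer both questions with a flow that is (i) *autonomous* (the force is a fixed rational trigonometric polynomial); (ii) *Eulerian* (the tape is stored in the velocity, and halting means return to the laminar state); and (iii) *robust* (the admissible error does not depend on the length of the computation). The obstacle is that switching elements need general nonlinearities, while the equations offer a single quadratic one. We remove it with short waves, in a step that resembles the Invariant Energy Quadratization (IEQ) method, as used by Yang and Ju [24]. There a potential $G$ is written as $W^2-B$ with $W=\sqrt{G+B}$, and $W$ becomes an independent unknown. We apply a similar substitution to a stress tensor. The auxiliary unknowns become wave amplitudes, their squares form the Reynolds stress, and the shift $B$ disappears into the pressure.

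Section 2 introduces the model and states the main theorem. Section 3 constructs laminar flows whose disturbances follow a prescribed infinite network. Section 4 programs the network and completes the proof, and Section 5 discusses the scope of the result.

## 2. The forced model and its relaminarization problem

We write points of $\mathbb R^3$ as $(x,z)$ with $x=(x_1,x_2)$, and consider

$$\partial_t\mathbf u+\operatorname{div}(\mathbf u\otimes\mathbf u)+\nabla p=\Delta\mathbf u+f,\qquad \operatorname{div}\mathbf u=0. \tag{2.1}$$

A *rational flow* is a divergence-free, $2\pi$-periodic trigonometric polynomial $U$ with zero mean and rational coefficients. It is a steady solution for the force $f=U\cdot\nabla U-\Delta U$.

Put $a\odot b=a\otimes b+b\otimes a$, and let $\mathbb P$ be the Leray projector. The disturbance $u=\mathbf u-U$ is understood as the mild solution

$$u=e^{t\Delta}u_0-\mathcal O(U\odot u+u\otimes u),\qquad \mathcal OF(t)=\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}F(s)\,ds. \tag{2.2}$$

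Throughout, $\|\cdot\|$ is the supremum norm. The kernel of $e^{t\Delta}\mathbb P\operatorname{div}$ has $L^1$ norm $Ct^{-1/2}$. Consequently, for bounded, uniformly continuous, divergence-free $u_0$, (2.2) has a unique local solution. It is continuous in this norm, smooth for $t>0$, and continues as long as it is bounded (cf. [10]).

Let $R=\operatorname{diag}(1,-1)$. For an integer $\lambda\ge4$, let $\mathcal X_\lambda$ consist of such fields $u_0$ that

- have periods $2\pi$ in $x_2$ and $2\pi/\lambda$ in $z$;
- have zero average over $(x_2,z)$;
- are equivariant under the half-turn $(x,z)\mapsto(Rx,-z)$.

If a symmetric tensor $F$ has these periods and is equivariant, then $e^{t\Delta}\mathbb P\operatorname{div}F$ has zero average over $(x_2,z)$. Indeed, the averages of $F_{21}$ and $F_{31}$ vanish, and that of $F_{11}$ produces a gradient. Hence (2.2) preserves $\mathcal X_\lambda$ when $U\in\mathcal X_\lambda$. Splitting $e^{t\Delta}$ into two equal factors gives, for such $u$ and $F$,

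$$\|e^{t\Delta}u\|\le Ce^{-t}\|u\|,\qquad \|e^{t\Delta}\mathbb P\operatorname{div}F\|\le Ct^{-1/2}e^{-t/2}\|F\|. \tag{2.3}$$

For any $u$ and $F$ with period $2\pi/\lambda$ and zero average in $z$, we have likewise

$$\|e^{t\Delta}u\|\le Ce^{-\lambda^2t}\|u\|,\qquad \|e^{t\Delta}\mathbb P\operatorname{div}F\|\le Ct^{-1/2}e^{-\lambda^2t/2}\|F\|. \tag{2.4}$$

These constants are absolute.

A *profile* is a continuous function of $x$ that is odd and $2\pi$-periodic in $x_2$ and compactly supported in $x_1$.

**Theorem 2.1.** *Let $\mathcal A\subset\mathbb N$ be recursively enumerable. There exist $\lambda$, a rational flow $U\in\mathcal X_\lambda$, constants $\rho,c>0$, and profiles $h_0,h_1$, piecewise linear in $x/2\pi$ with rational data, with the following properties. The flow $U$ is locally exponentially stable in $\mathcal X_\lambda$. For every $n\in\mathbb N$ and every $u_0\in\mathcal X_\lambda$ with*

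$$\Big\|u_0-\Big(h_0(x)+\sum_{i=1}^nh_1(x-2\pi ie_1)\Big)e_3\Big\|\le\rho, \tag{2.5}$$

*the solution of (2.2) is global and bounded, and*

1. *if $n\in\mathcal A$, then $\|u(t)\|\to0$ exponentially;*
2. *if $n\notin\mathcal A$, then $\liminf_{t\to\infty}\|u(t)\|\ge c$.*

Taking for $\mathcal A$ the halting set, we obtain one fixed rational flow for which no algorithm decides, given $n$, whether the $n$-th disturbance dies out.

## 3. Construction of the laminar flow

Three things have to be built: an arbitrary nonlinearity, wires, and memory that changes slowly compared with the transients in the wires. We treat them in this order. The general strategy of realizing prescribed dynamics through the coefficients of a parabolic equation is due to Poláčik [17]; see also [23].

**3.1. Transformed system.** Let $\Theta(x)$ be a real trigonometric polynomial, odd in $x_2$. Let $W_k(x)$, $k\ge1$, be finitely many $\mathbb C^2$-valued trigonometric polynomials with $\overline{W_k(Rx)}=RW_k(x)$. Then

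$$U=\lambda\Theta e_3+W,\qquad W=\sum_k\operatorname{Re}\Big[\Big(W_k+\frac{i\operatorname{div}W_k}{k\lambda}e_3\Big)e^{ik\lambda z}\Big] \tag{3.1}$$

belongs to $\mathcal X_\lambda$.

We denote the $z$-average by $\langle\cdot\rangle$ and horizontal components by the subscript $H$. Decompose $u=v+\lambda\vartheta e_3+w$, where $v=\langle u_H\rangle$ and $\langle w\rangle=0$. The scalar $\vartheta$ is odd in $x_2$. With $\theta=\Theta+\vartheta$, $\Pi=W\odot w+w\otimes w$ and $\mathcal HF=\int_0^te^{(t-s)\Delta}\operatorname{div}F\,ds$, equation (2.2) is equivalent to

$$v=e^{t\Delta}v_0-\mathcal O\big(v\otimes v+\langle\Pi_{HH}\rangle\big), \tag{3.2}$$

$$\vartheta=e^{t\Delta}\vartheta_0-\mathcal H\big(\theta v+\lambda^{-1}\langle\Pi_{3H}\rangle\big), \tag{3.3}$$

$$w=e^{t\Delta}w_0-\mathcal O\big(\lambda e_3\odot(\theta w+\vartheta W)+v\odot(W+w)+\Pi-\langle\Pi\rangle\big). \tag{3.4}$$

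For large $\lambda$, the amplitudes of $w$ will be close to $A_k(x,\vartheta)$, where

$$A_k(x,s)=\frac{-isW_k}{k+i(\Theta+s)}.$$

Since $W_k+A_k=W_k(k+i\Theta)/(k+i(\Theta+s))$, these amplitudes give $\langle\Pi_{HH}\rangle$ the value $Q(x,\vartheta)$, where

$$Q(x,s)=\frac12\sum_k\operatorname{Re}(W_k\otimes\overline{W_k})\Big(\frac{k^2+\Theta^2}{k^2+(\Theta+s)^2}-1\Big). \tag{3.5}$$

On a time interval starting at $0$, we put $\|g\|_\beta=\sup_te^{\beta t}\|g(t)\|$. The convolution of $\lambda t^{-1/2}e^{-\lambda^2t/2}$ with $e^{-\beta t}$ is at most $Ce^{-\beta t}$ for $0\le\beta\le\lambda$. By (2.4), there is thus an absolute $c_0\in(0,1)$ with the following property:

$(*)$ *If $|\theta|\le c_0$, the map $w\mapsto\lambda\mathcal O(e_3\odot\theta w)$ on fields with $\langle w\rangle=0$ has norm at most $1/2$ for $\sup_t\|w(t)\|/g(t)$, where $g$ is any positive combination of such exponentials.*

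In the next lemma, $C_*$ and the implied constants depend on $\Theta$ and the $W_k$, but not on $\lambda$ or the time interval.

**Lemma 3.1.** *Let $\lambda$ be large. Suppose that $\|w_0\|\le1$, and that $\|v\|\le1$ and $\|\Theta\|+\|\vartheta\|\le c_0$ on $[0,t_1]$. Then $\|w\|\le C_*$ there.*

*Moreover, take any subinterval, with time and initial data referred to its left end. Let $\beta\in\{0,1/4\}$ and $\Lambda=\|v\|_\beta+\|\vartheta\|_\beta+\|w_0\|$. Then $\|w\|_\beta\le C_*\Lambda$ and*

$$v=e^{t\Delta}v_0-\mathcal O\big(v\otimes v+Q(x,\vartheta)\big)+E_1,\qquad \vartheta=e^{t\Delta}\vartheta_0-\mathcal H(\theta v)+E_2, \tag{3.6}$$

*with $\|E_1\|_\beta+\|E_2\|_\beta\le C_*\lambda^{-1/2}\Lambda$.*

*Proof.* From (3.4), (2.4) and $(*)$ we get $\|w\|_0\le C_*+C_*\lambda^{-1}(1+\|w\|_0)^2$. A continuity argument gives $\|w\|_0\le C_*$ for large $\lambda$. Hence $|\Pi|\le C_*|w|$, and the same estimate with weights gives $\|w\|_\beta\le C_*\Lambda$. The bound on $E_2$ follows from (3.3) and (2.3).

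To identify $w$, we smooth $\vartheta$ by solving

$$(\partial_t-\Delta)\vartheta^\flat=\lambda(\vartheta-\vartheta^\flat),\qquad\vartheta^\flat(0)=0.$$

Duhamel's formula gives $\|\vartheta^\flat\|_\beta+\lambda^{-1/2}\|\nabla\vartheta^\flat\|_\beta\le C\|\vartheta\|_\beta$. Also, $(\partial_t-\Delta+\lambda)(\vartheta-\vartheta^\flat)$ is minus the divergence of the flux in (3.3). Therefore

$$\|(\vartheta-\vartheta^\flat)(t)\|\le C_*\Lambda g(t),\qquad g(t)=e^{-\lambda t}+\lambda^{-1/2}e^{-\beta t}. \tag{3.7}$$

Define the horizontal fields

$$w^\flat=\sum_k\operatorname{Re}\big[A_k(x,\vartheta^\flat)e^{ik\lambda z}\big],\qquad b=(\Theta+\vartheta^\flat)w^\flat+\vartheta^\flat W_H.$$

The definition of $A_k$ says that $-\partial_z^2w^\flat+\lambda\partial_zb=0$. Thus

$$(\partial_t-\Delta)w^\flat+\lambda\operatorname{div}(e_3\odot b)=(\partial_t-\Delta_x)w^\flat+\lambda(\operatorname{div}b)e_3. \tag{3.8}$$

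By the chain rule and $A_k(x,0)=0$, the right side is $O(\lambda^{3/2}\Lambda)$ in $\|\cdot\|_\beta$. It has zero $z$-average, so it is the $z$-derivative of a field of zero average and size $O(\lambda^{1/2}\Lambda)$.

Furthermore, $(I-\mathbb P)w^\flat=\nabla\Delta^{-1}\operatorname{div}w^\flat=O(\lambda^{-1/2}\Lambda)$, because $\nabla\Delta^{-1}=-\int_0^\infty\nabla e^{t\Delta}dt$ has norm $O(\lambda^{-1})$ on functions of zero $z$-average. We apply $\mathbb P$ to (3.8) and use $w^\flat(0)=0$ and (2.4) to find

$$\|w^\flat+\lambda\mathcal O(e_3\odot b)\|_\beta\le C_*\lambda^{-1/2}\Lambda.$$

Subtract this relation from (3.4), and note that

$$\theta w+\vartheta W_H-b=\theta(w-w^\flat)+(\vartheta-\vartheta^\flat)(w^\flat+W_H).$$

The first term on the right is absorbed by $(*)$, and the second is controlled by (3.7). The remaining terms under $\mathcal O$ in (3.4) contribute $O(\lambda^{-1}\Lambda)$. Hence $\|(w-w^\flat)(t)\|\le C_*\Lambda g(t)$.

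Using (3.7) once more, we get $\|\langle\Pi_{HH}\rangle-Q(x,\vartheta)\|\le C_*\Lambda g(t)$. The convolution of $g$ with $t^{-1/2}e^{-t/2}$ is at most $C\lambda^{-1/2}e^{-\beta t}$, which bounds $E_1$. □

We now prescribe the stress. Let $\Sigma=\mathbb R\times(0,\pi)$. We call a pair $(\Theta,T)$, $2\pi$-periodic in $x_1$ and $x_2$, *admissible* if:

- $\Theta$ is continuous, odd in $x_2$, and $\|\Theta\|\le c_0/2$;
- $T(x,s)$ is a symmetric $2\times2$ matrix, bounded and continuous together with $\partial_sT$, with $T(x,0)=0$ and $T(Rx,-s)=RT(x,s)R$;
- $\Theta\ge\Theta_*$, for a constant $\Theta_*>0$, at all $x\in\overline\Sigma$ where $T(x,\cdot)\not\equiv0$.

For $\varepsilon>0$ we write $V=v/\varepsilon$ and $Y=\vartheta/\varepsilon$.

**Theorem 3.2.** *For every admissible pair and every $\nu>0$, there exist $\varepsilon$, $\lambda$ and a rational flow $U\in\mathcal X_\lambda$ such that the following holds. If $u_0\in\mathcal X_\lambda$ and $\|V_0\|,\|Y_0\|,\|w_0\|/\varepsilon\le1$, then $u$ is global and bounded, and*

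$$\big\|Y-e^{t\Delta}Y_0+\mathcal H(\Theta e^{t\Delta}V_0)-\mathcal H\big(\Theta\,\mathcal OT(x,Y)\big)\big\|\le\nu\qquad(t\ge0). \tag{3.9}$$

*If $T(x,Y)\equiv0$ on a time interval starting at $t_0$, then $\|u(t)\|\le C_Ue^{-(t-t_0)/4}\|u(t_0)\|$ on that interval.*

*Proof.* Put $A=C_1(1+\sup|T|)$ with a large absolute constant $C_1$, and fix a small $\nu'>0$. Choose $\varepsilon$ with $\varepsilon A\le\min(\nu',c_0/4,\Theta_*/2)$.

For $x\in\Sigma$ and $y\in[0,1]$, let $\tau(x,y)$ be $\varepsilon T(x,(\sqrt y-\Theta)/\varepsilon)$ times a smooth cutoff in $y$ that vanishes near $0$ and equals $1$ for $y\ge\Theta_*^2/4$. Extend it periodically with $\tau(Rx,y)=R\tau(x,y)R$. Then

$$\tau\big(x,(\Theta+\varepsilon s)^2\big)=\varepsilon T(x,s)\qquad(x\in\mathbb R^2,\ |s|\le A).$$

The functions $(k^2+y)^{-1}$ span a dense subspace of $C^1[0,1]$. Indeed, if a functional annihilates them, its value on $(\omega+y)^{-1}$ is holomorphic in $\omega$ near infinity and has zeros accumulating there. This value vanishes identically, so the functional annihilates all polynomials.

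By a partition of unity in $x$, we can therefore approximate $\tau$ and $\partial_y\tau$ uniformly by a finite sum $\sum_kS_k(x)/(k^2+y)$ and its derivative. The matrices $S_k$ are continuous, periodic and symmetric, with $S_k(Rx)=RS_k(x)R$.

Choose a constant $B$ so that every $S_k+BI$ is positive definite, and introduce the auxiliary variables

$$\Xi_k=\sqrt{2(S_k+BI)},\qquad W_k=\frac{\Xi_k(e_1+ie_2)}{k+i\Theta}. \tag{3.10}$$

They satisfy $\overline{W_k(Rx)}=RW_k(x)$, and (3.5) becomes

$$Q(x,s)=\sum_k(S_k+BI)\Big(\frac1{k^2+(\Theta+s)^2}-\frac1{k^2+\Theta^2}\Big).$$

If the approximation of $\tau$ is close enough, there is thus a scalar function $q$ with

$$|\varepsilon^{-1}Q(x,\varepsilon s)-T(x,s)-q(x,s)I|\le\nu'|s|\qquad(|s|\le A). \tag{3.11}$$

Next we replace $\Theta$ and the $W_k$ in (3.1) and (3.5) by uniformly close rational trigonometric polynomials with the same symmetries. We may assume that $\Theta$ changes by at most $\min(\nu',c_0/4)$. Since $\partial_sQ$ depends continuously on the values of these functions, we may also keep (3.11), with $2\nu'$ in place of $\nu'$. Finally, we take $\lambda$ so large that Lemma 3.1 applies and $C_*\lambda^{-1/2}\le\nu'$.

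The term $qI$ is a pressure, so $\mathcal O(qI)=0$. As long as $\|V\|_0+\|Y\|_0\le A$, division of (3.6) by $\varepsilon$ gives

$$V=e^{t\Delta}V_0-\mathcal OT(x,Y)+E_1',\qquad Y=e^{t\Delta}Y_0-\mathcal H(\Theta V)+E_2', \tag{3.12}$$

with the original $\Theta$ and

$$\|E_i'\|_\beta\le C\nu'\big(\|V\|_\beta+\|Y\|_\beta+\|w_0\|/\varepsilon\big).$$

For $\beta=0$, (2.3) yields $\|V\|_0+\|Y\|_0\le C(1+\sup|T|)+C\nu'(A+1)\le A/2$. The bound therefore persists, and $w$ is bounded by Lemma 3.1, so the solution is global. Eliminating $V$ gives (3.9) when $\nu'$ is small.

If $T(x,Y)$ vanishes from time $t_0$ on, we use (3.12) from that time with $\beta=1/4$ and absorb the errors. Together with the weighted bound on $w$, this proves the last assertion. □

**Remark 3.1.** *Formula (3.10) resembles a matrix form of the IEQ substitution $W=\sqrt{G+B}$ of [24]. Shifted square roots also serve as wave amplitudes in convex integration [5]. The dependence of a forced wave on the mean velocity that sweeps it is the mechanism of the anisotropic kinetic alpha effect of Frisch, She and Sulem [7].*

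**3.2. Point sensors.** We fix distinct points $x_j\in\Sigma$, called sensors, forming a $2\pi$-periodic family in $x_1$ with finitely many per period. All objects attached to sensors are periodic in the same way. For a matrix of time kernels, we put

$$[K]=\sup_l\sum_j\|K_{lj}\|_{L^1(0,\infty)},$$

and $*$ denotes convolution in time.

Let $G$ be the heat kernel of the plane. Let $G_j$ and $G_j^N$ be the Dirichlet and Neumann heat kernels of $\Sigma$ with pole $x_j$. Since $\operatorname{curl}\operatorname{div}(gR)=-2\partial_1\partial_2g$, a unit stress impulse $R$ at $x_j$, extended by symmetry, generates under $\mathcal O$ the velocity $\nabla^\perp\Psi_j$, where

$$\Psi_j(t)=2\int_t^\infty\partial_1\partial_2G_j^N(s)\,ds.$$

The corresponding kernel of the plane is, in polar coordinates,

$$\Psi=p(t,r)\sin2\varphi,\qquad p=r^2\int_t^\infty\frac{G(s,r)}{4s^2}\,ds=r^{-2}p(t/r^2,1),\qquad\int_0^\infty p\,dt=\frac1{4\pi}. \tag{3.13}$$

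Both $\nabla G$ and $\nabla\Psi$ have norm $O(1/r)$ in $L^1(dt)$.

The image and eigenfunction expansions of the heat kernels give two further facts. At a fixed positive distance from $x_j$, all spatial derivatives of $G_j$ and $\Psi_j$ are $O(e^{-c(t+|x-x_j|)})$. Near $x_j$, after subtraction of the plane kernels, all derivatives of positive order are $O((1+t)^{-3/2})$.

With $\partial=(\partial_1-i\partial_2)/2$, a *multipole* is a finite sum $D=\operatorname{Re}\sum_{m\ge1}c_m\partial^m$ with $c_m\in\mathbb C$. Given multipoles $D_j$, we define

$$K_{lj}(t)=(D_jG_l)(t,x_j),\qquad t>0. \tag{3.14}$$

Since $\partial^mG(t,0)=0$, the diagonal entries involve only the regular part of $G_j$. Hence $[K]<\infty$.

**Lemma 3.3.** *For small $h$ there is a smooth function $\Theta^h$ on $\Sigma$, periodic in $x_1$ and supported in the annuli $h\le|x-x_j|\le2h$, such that*

$$K_{lj}^h=-\int_\Sigma\Theta^h\,\nabla G_l*\nabla^\perp\Psi_j\,dx$$

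*satisfies $[K^h-K]\to0$ as $h\to0$. The convolution includes the scalar product.*

*Proof.* By linearity it suffices to treat one order $m\ge1$ at one sensor $x_i$ and its translates. In polar coordinates about $x_i$, take

$$\Theta^h=h^{-m}a(r/h)\operatorname{Re}\big(ce^{i(m+2)\varphi}\big),\qquad 0\le a\in C_c^\infty(1,2),\quad a\not\equiv0.$$

Only the angular mode $m+2$ of the integrand contributes. Near $x_i$, split $G_l$ and $\Psi_j$ into smooth parts and plane kernels. The plane kernels are present only for $l=i$ and $j=i$, respectively. The angular mode $k$ of a smooth function is $O(r^k)$. We estimate the four products in $L^1(dt)$.

The product of the two smooth parts contributes $O(h^{-m}h^2h^{m+2})=O(h^4)$.

The product of the two plane kernels contains only the angular mode $2$, and contributes nothing.

The product of $\nabla G$ with $\nabla^\perp\psi$, for a smooth part $\psi$, is $-r^{-1}G_r*\psi_\varphi$. Its mode $m+2$ is $O(r^m)$, so it contributes $O(h^2)$.

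The last product is $r^{-1}(\Psi_r*g_\varphi-\Psi_\varphi*g_r)$, where $g$ is the smooth part of $G_l$. Only the modes $m$ and $m+4$ of $g$ matter. Their sum is

$$r^m\operatorname{Re}\big(\gamma(t)e^{im\varphi}\big)+O(r^{m+1}),\qquad\gamma=\frac2{m!}\,\partial^mg(t,x_i).$$

The remainder has gradient $O(r^m)$ and contributes $O(h)$. By (3.13), the main term contributes $h^{-2}k_m(\cdot/h^2)*\operatorname{Re}(\bar c\gamma)$, where $k_m\in L^1$ is independent of $h$. To find its integral we replace $\Psi$ by its time integral $\sin(2\varphi)/4\pi$, which gives

$$\int_0^\infty k_m\,dt=\frac m4\int a(r)r^{m-1}dr>0.$$

By the approximate identity property, this contribution converges in $L^1$ to a fixed positive multiple of $\operatorname{Re}(\bar c\,\partial^mG_l(t,x_i))$. A suitable choice of $c$ gives (3.14).

All the bounds carry a factor that decays exponentially in $|x_l-x_i|+|x_j-x_i|$. They can therefore be summed over the sensors, by dominated convergence and periodicity. □

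**Theorem 3.4.** *Let multipoles $D_j$, functions $N_j\in C_c^\infty(\mathbb R)$ with $N_j(0)=0$, and $\nu>0$ be given. There exist $\varepsilon,\lambda,r,\rho>0$ and a rational flow $U\in\mathcal X_\lambda$ with the following property.*

*Let $Y^\circ$ be odd and $2\pi$-periodic in $x_2$, $1$-Lipschitz, and bounded by $1/2$. Let $u_0\in\mathcal X_\lambda$ satisfy $\|u_0-\varepsilon\lambda Y^\circ e_3\|\le\rho$. Then $u$ is global and bounded. With $y_j(t)=Y(x_j,t)$, we have for $|x-x_l|\le r$ and $t\ge0$*

$$\Big|Y(x,t)-e^{t\Delta}Y^\circ(x_l)-\sum_jK_{lj}*N_j(y_j)\Big|\le\nu. \tag{3.15}$$

*The decay estimate of Theorem 3.2 holds on any time interval on which $N_j(Y)=0$ in every disc $|x-x_j|\le r$.*

*Proof.* Fix $h$ with $[K^h-K]\sup_j\|N_j\|\le\nu/2$, and extend $\Theta^h$ oddly and periodically. For small $r<h/2$, let $\zeta_r=r^{-2}\zeta(\cdot/r)$, where $\zeta$ is a smooth probability density supported in the unit disc. With $a_0=c_0/(2\|\Theta^h\|+2)$, put on $\Sigma$

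$$\Theta=a_0(\Theta^h+r^3\sin x_2),\qquad T(x,s)=a_0^{-1}\sum_j\zeta_r(x-x_j)N_j(s)R.$$

This pair, extended by symmetry, is admissible. Apply Theorem 3.2 with accuracy $r$, and set $\rho=\varepsilon r/2$. Since $a_0T=O(r^{-2})$, the term $r^3\sin x_2$ contributes $O(r)$ to (3.9). Hence

$$Y=e^{t\Delta}Y^\circ+\mathcal H\big(\Theta^h\mathcal O(a_0T(x,Y))\big)+O(r), \tag{3.16}$$

with constants independent of $r$ and $t$.

The discs are at distance at least $h/2$ from the support of $\Theta^h$. By the kernel bounds, $\Theta^h\mathcal O(a_0T)$ is bounded independently of $r$. For the same reason, the second term of (3.16) is Lipschitz on the discs, uniformly in $r$. Thus $Y=y_j+O(r)$ on the $j$-th disc.

We may now replace $N_j(Y)$ by $N_j(y_j)$, the density $\zeta_r$ by a point mass, and $x$ by $x_l$, each at a cost $O(r)$. The second term of (3.16) becomes $\sum_jK_{lj}^h*N_j(y_j)$. Taking $r$ small proves (3.15). The last assertion is that of Theorem 3.2. □

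**3.3. Memory cells.** A *network* has units $p\in\{1,\dots,N\}\times\mathbb Z$, a real matrix $M$ of finite range, and functions $\sigma_p\in C_c^\infty(\mathbb R)$ that vanish on $[-1/4,1/4]$. Both $M$ and $\sigma$ are invariant under the shift of $\mathbb Z$. An *$\epsilon_0$-trajectory* is a Lipschitz curve $Z:[0,\infty)\to\ell^\infty$ such that

$$\Big|Z_p'+Z_p-\sum_qM_{pq}\sigma_q(Z_q)\Big|\le\epsilon_0\quad\text{a.e., for all }p. \tag{3.17}$$

**Theorem 3.5.** *Let a network, $L_0>0$ and $\epsilon_0\in(0,1/16)$ be given. There exist $\lambda$, a rational flow $U$ that is locally exponentially stable in $\mathcal X_\lambda$, periodic families of points $c_p\in\Sigma$ and profiles $H_p$, and constants $\varepsilon,\rho,\eta,t_*>0$ with the following property.*

*Let $\|Z^0\|\le L_0$, and let $u_0\in\mathcal X_\lambda$ lie within $\rho$ of $\sum_pZ_p^0H_pe_3$. Then $u$ is global and bounded, and there is an $\epsilon_0$-trajectory with $Z(0)=Z^0$ such that*

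$$|Y(c_p,t)-Z_p(\eta t)|\le\epsilon_0\qquad\text{for all $p$ and }t\ge t_*. \tag{3.18}$$

*If $\|Z\|\le1/8$ for all large times, then $u$ decays exponentially.*

*Proof.* *Step 1: wires.* Place distinct points $c_p$ periodically in $\Sigma$. Let $\Gamma_p$ be the Dirichlet Green function with pole $c_p$, that is, the time integral of the heat kernel.

For fixed $q$, the vectors $(D\Gamma_p(c_q))_{p\ne q}$, with $D$ a multipole, are dense in $\ell^1$. To see this, let $(\xi_p)\in\ell^\infty$ annihilate them. The function $\Gamma=\sum_{p\ne q}\xi_p\Gamma_p$ is harmonic off its poles, and the holomorphic function $\partial\Gamma$ vanishes to infinite order at $c_q$. So $\Gamma$ is constant and has no logarithmic singularity, which forces $\xi=0$.

By periodicity, we can therefore fix multipoles $D_q$, all of order at most some $m\ge1$, with

$$\sup_p\sum_{q\ne p}|2D_q\Gamma_p(c_q)-M_{pq}|\,\|\sigma_q\|\le\epsilon_0/2. \tag{3.19}$$

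*Step 2: a feedback loop.* Fix a multiple $J$ of $6$ with $J\ge m+4$. For small $\delta$, identifying $\mathbb R^2$ with $\mathbb C$, we use the sensors

$$c_p,\qquad a_p=c_p+\delta,\qquad b_p=c_p+\delta e^{i\pi/3}.$$

Put $\alpha=\delta^{m+3}$ and $D^0=\frac{4\pi}{(J-1)!}\delta^J\operatorname{Re}\partial^J$. We have $\partial^JG(t,x)=(-\bar x/4t)^JG(t,x)$. Hence the multipole $D^0$ at one vertex of a triangle acts on each of the other two through the kernel

$$\kappa_\delta(t)=\delta^{-2}\kappa(t/\delta^2),\qquad\kappa(t)=\frac{(4t)^{-J}e^{-1/4t}}{(J-1)!\,t}.$$

Its remaining contributions to (3.14) have norm $O(\delta^J)$. The function $\kappa$ is a probability density with finite second moment. Let $\mu$ be its mean.

We claim that, for continuous $X$ and bounded $F$ on an interval starting at $0$,

$$X=\kappa_\delta*X+F\ \Longrightarrow\ X(t)=\frac1{\mu\delta^2}\int_0^tF+O(\sup|F|), \tag{3.20}$$

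$$X=-\kappa_\delta*X+F\ \Longrightarrow\ X=O(\sup|F|), \tag{3.21}$$

uniformly in $\delta$ and in the length of the interval. The first statement is Stone's decomposition of the renewal measure [19].

By scaling we may take $\delta=1$. We use the Paley–Wiener theorem [12, Ch. 2]: if $k\in L^1(0,\infty)$ and its Laplace transform satisfies $1+\hat k(\omega)\ne0$ for $\operatorname{Re}\omega\ge0$, then $1/(1+\hat k)$ is the transform of a finite measure. Since $\hat\kappa(0)=1$ and $|\hat\kappa|<1$ elsewhere in this half-plane, (3.21) follows.

For (3.20), put $\kappa_1=\int_t^\infty\kappa$ and $\kappa_2=\int_t^\infty\kappa_1$. Both are integrable, and

$$\frac1{1-\hat\kappa}-\frac1{\mu\omega}=\frac{\mu-\hat\kappa_1+\hat\kappa_2}{\mu(1-\hat\kappa+\hat\kappa_1)}.$$

The function $1-\hat\kappa+\hat\kappa_1=(1+\omega)(1-\hat\kappa)/\omega$ has no zero in the closed half-plane. So the right side is the transform of a finite measure, which proves (3.20).

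*Step 3: choice of the sensors.* Put

$$L_1=L_0+\sup_p\sum_q|M_{pq}|\,\|\sigma_q\|+1,\qquad L=L_0+L_1+1.$$

At $a_p$ and $b_p$ we use the multipole $D^0$ and a function $N_0\in C_c^\infty$ such that $N_0=0$ on $[-\delta\alpha,\delta\alpha]$ and

$$|N_0(s)|\le\min\big((1-\alpha)|s|,\,L+1\big),\qquad|N_0(s)-(1-\alpha)s|\le2\delta\alpha\ \text{ for }|s|\le L.$$

At $c_q$ we use the function $\sigma_q$ and the multipole $\alpha(D_q+\beta_qD^0)$. Let $\alpha\ell_{pq}$ be the sum of the kernels from $c_q$ to $a_p$ and to $b_p$, and put $\widetilde M_{pq}=\int_0^\infty\ell_{pq}$.

The contribution of $D_q$ to $\widetilde M_{qq}$ is $O(\delta^{-m})$, while that of $\beta_qD^0$ is $\beta_q(2+O(\delta^J))$. So we can choose $\beta_q=O(\delta^{-m})$ with $\widetilde M_{qq}=M_{qq}$. By (3.19) and the kernel bounds,

$$\sup_p\sum_q|\widetilde M_{pq}-M_{pq}|\,\|\sigma_q\|\le\frac{\epsilon_0}2+C\delta,\qquad\sup_p\sum_q\int_0^\infty(1+t)|\ell_{pq}|\,dt\le C\delta^{-m}. \tag{3.22}$$

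All kernels issuing from the points $c_q$ together have norm $O(\alpha\delta^{-m})=O(\delta^3)$.

Take a periodic family of smooth bumps $0\le\phi_p\le1$, independent of $\delta$, with disjoint compact supports in $\Sigma$ and $\phi_p=1$ near $c_p$. Extend them oddly and periodically in $x_2$, and set

$$\phi=\sum_pZ_p^0\phi_p,\qquad Y^\circ=-\tfrac12\mu\delta^2\Delta\phi.$$

For small $\delta$, Theorem 3.4 applies to $Y^\circ$. We use it with $\nu=\delta\alpha^2/8$, and put $H_p=-\frac12\varepsilon\lambda\mu\delta^2\Delta\phi_p$.

*Step 4: the slow dynamics.* As long as all $|y_{a_p}|$ and $|y_{b_p}|$ are at most $L$, (3.15) gives in each triangle

$$y_a=\kappa_\delta*y_b+F_a,\qquad y_b=\kappa_\delta*y_a+F_b,\qquad y_c=\kappa_\delta*X+F_c,$$

where $X=y_a+y_b$ and $F_a,F_b,F_c=O(\delta^2)$. More precisely,

$$F_a+F_b=\alpha\Big(-\kappa_\delta*X_p+\sum_q\ell_{pq}*\sigma_q(y_{c_q})+O(\delta)\Big)-\frac{\mu\delta^2}2\,\partial_t\big(e^{t\Delta}\phi(a_p)+e^{t\Delta}\phi(b_p)\big).$$

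It follows that $y_c=X+O(\delta^2)$, and by (3.21) that $y_a-y_b=O(\delta^2)$.

We apply (3.20) to $X$, using the elementary bound

$$\Big|\int_0^tk*g-\int_0^\infty k\cdot\int_0^tg\Big|\le\sup|g|\int_0^\infty s|k(s)|\,ds.$$

With $\eta=\alpha/(\mu\delta^2)$ we have $\eta\delta^{-m}=O(\delta)$. Thus (3.22) yields

$$X_p(t)=\widetilde Z_p(\eta t)-\tfrac12\big(e^{t\Delta}\phi(a_p)+e^{t\Delta}\phi(b_p)\big)+O(\delta), \tag{3.23}$$

where

$$\widetilde Z_p(\eta t)=Z_p^0+\eta\int_0^t\Big(-X_p+\sum_q\widetilde M_{pq}\sigma_q(y_{c_q})+O(\delta)\Big).$$

The middle term of (3.23) is at most $\min(L_0,Ce^{-t})$ in modulus. The last integrand therefore equals $-\widetilde Z_p+\sum_qM_{pq}\sigma_q(\widetilde Z_q)$ up to two errors, bounded by $\epsilon_0/2+C\delta$ and by $Ce^{-t}$.

Define $Z$ by omitting the second error from the integral. Then $Z-\widetilde Z=O(\eta)$, and $Z$ satisfies (3.17) when $\delta$ is small. In particular $\|Z\|\le L_1$, and so $|y_a|,|y_b|\le(L_0+L_1)/2+C\delta<L$. By continuity, our assumption on $y_a$ and $y_b$ holds for all time. Now (3.23) gives (3.18).

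*Step 5: decay.* Suppose that $\|Z\|\le1/8$ eventually. By (3.18) and (3.15), $|Y|<1/4$ on all discs around the $c_p$ for large $t$, so $\sigma_p(Y)=0$ there.

Let $y^*=\limsup_{t\to\infty}\sup_p\max(|y_{a_p}|,|y_{b_p}|)$. Passing to the limit in (3.15), we obtain

$$y^*\le(1-\alpha)(1+C\delta^J)y^*+\nu.$$

Since $\delta^J\le\delta\alpha$, this implies $y^*\le2\nu/\alpha=\delta\alpha/4$. Hence $N_0(Y)=0$ on all the other discs for large $t$, and Theorem 3.4 gives exponential decay.

Finally, all the sensor functions vanish near zero. The same decay estimate and a continuity argument therefore show that $U$ is locally exponentially stable. □

## 4. Simulation of Turing machines

It remains to program a network. We use the correspondence between paths on a cube and switching differential equations of Glass and Pasternack [11], and the hidden-unit construction of Funahashi and Nakamura [9].

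**4.1. A Boolean system.** We use Turing programs on a two-sided binary tape, with the instructions *write a given bit*, *move left*, *move right*, *branch on the scanned bit*, and *stop*. The input $n$ is a block of ones in cells $1,\dots,n$, with the head at $0$.

Choose a program that stops exactly for $n\in\mathcal A$. By keeping end markers and erasing the tape at the end, we arrange that it reaches *stop* only when the tape holds a single $1$, under the head. By inserting idle instructions, we arrange that its flow chart has no cycle of length one or two.

Each cell carries its tape bit and one further bit, called a token, for every instruction. Initially, the only token present is that of the first instruction, in cell $0$. One bit is flipped at a time, as follows.

1. Suppose one token is present. If its instruction is to write a bit different from the scanned one, or is *stop* with scanned bit $1$, flip the scanned bit. If it is *stop* with scanned bit $0$, remove the token. Otherwise, create the token of the next instruction at the next head position.
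2. Suppose two tokens are present, and their instructions are joined by an arrow of the flow chart. Remove the token at the tail of the arrow.
3. In all other cases, do nothing.

Let $s^0,s^1,\dots$ be the resulting states, and let $p_k$ be the bit flipped between $s^k$ and $s^{k+1}$. If $n\in\mathcal A$, the run ends at the zero state. Otherwise it is infinite, and any two consecutive states share a token.

Each instruction produces an optional tape flip, the creation of the next token, and the removal of its own token. With our two conventions on the program, it follows that any three consecutive $p_k$ are distinct.

Let $f_p(s)$ be the value that the rules assign to bit $p$ after all cells at distance greater than $2$ from it are set to zero. Then $f(0)=0$, and $f(s^k)=s^{k+1}$ along the run. Indeed, if only one of two tokens is visible, it is at distance $2$, and rule 1 acts only within distance $1$ of a token.

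Each $f_p$ depends on $d$ bits, where $d$ is five times the number of bits per cell. Put $\gamma=\min(10^{-3},1/(20\sqrt d))$. Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ below $\frac12-\gamma$ and to $1$ above $\frac12+\gamma$. Define $F_p(Z)$ as the multilinear extension of $f_p$, evaluated at the numbers $\chi(Z_q)$.

**Lemma 4.1.** *Let $Z$ be a Lipschitz curve in $\ell^\infty$ with $Z(0)=s^0$ and $|Z_p'+Z_p-F_p(Z)|\le\gamma$ for all $p$. If $n\in\mathcal A$, then $\|Z\|\le2\gamma$ for large times. If $n\notin\mathcal A$, then $\|Z\|\ge1/2$ at all times.*

*Proof.* We construct times $t_k$, starting from $t_0=0$, at which $|Z_p-s_p^k|$ is at most $\frac12-\gamma$ for $p=p_{k-1}$, at most $0.36$ for $p=p_{k-2}$, and at most $0.3$ for all other $p$. The last group includes $p_k$.

After $t_k$, as long as $|Z_p-s_p^k|\le\frac12-\gamma$ for all $p\ne p_k$, the vector $\chi(Z)$ lies on the segment from $s^k$ to $s^{k+1}$. Thus $F_p(Z)=s_p^{k+1}$ for every $p\ne p_{k+1}$. The same holds for $p_{k+1}$ until $Z_{p_k}$ enters $[\frac12-\gamma,\frac12+\gamma]$.

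The distance $D=|Z_{p_k}-s_{p_k}^{k+1}|$ starts in $[0.7,1.3]$ and satisfies $|D'+D|\le\gamma$. Let $t_{k+1}$ be the time at which it reaches $\frac12-\gamma$. Then $\ln(7/5)\le t_{k+1}-t_k\le1$, and $Z_{p_k}$ spends a time at most $5\gamma$ in the threshold interval.

For $p\ne p_k,p_{k+1}$, we have

$$|Z_p(t)-s_p^k|\le e^{-(t-t_k)}|Z_p(t_k)-s_p^k|+\gamma\big(1-e^{-(t-t_k)}\big).$$

For $p_{k+1}$ the same bound holds with $5\gamma$ added. Its initial distance is at most $0.36$, since $p_{k+1}\ne p_{k-1}$.

Only $p_{k-1}$ can start at the distance $\frac12-\gamma$, and by continuity of $F$ that distance initially decreases. So our standing assumption persists up to $t_{k+1}$. The inequalities $\frac57\cdot\frac12+\gamma<0.36$ and $\frac57\cdot0.36+6\gamma<0.3$ close the induction.

If the run ends, then $F(Z)=0$ from the last $t_k$ on, and $\limsup\|Z\|\le\gamma$. Otherwise $t_k\to\infty$, and a token shared by $s^k$ and $s^{k+1}$ has $Z_p\ge1/2$ on $[t_k,t_{k+1}]$. □

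**4.2. The network.** Each $F_p$ is continuous and vanishes on the closed ball of radius $1/4$ in $\mathbb R^d$. We claim that it is a uniform limit on $[-1,2]^d$ of finite sums of functions $\sigma(\omega\cdot Z)$, with $|\omega|=1$ and $\sigma\in C_c^\infty(\mathbb R\setminus[-\frac14,\frac14])$.

Helgason's support theorem [13, Ch. I] says that a compactly supported distribution is supported in a closed ball if its Radon transform vanishes on all hyperplanes missing that ball. A measure on the cube that annihilates all the functions $\sigma(\omega\cdot Z)$ is therefore supported in the ball of radius $1/4$, and so annihilates $F_p$. The Hahn–Banach theorem proves the claim.

Choose such sums $\sum_{a\in I_p}\sigma_a(\omega_a\cdot Z)$, invariant under shifts, that approximate the $F_p$ within $\gamma/2$. For every term $a$ we add a hidden unit $Z_a$, and put $\Phi_p=\sum_{a\in I_p}\sigma_a(Z_a)$. The equations

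$$Z_p'=-Z_p+\Phi_p,\qquad Z_a'=-Z_a+\omega_a\cdot\Phi \tag{4.1}$$

form a network in the sense of Section 3.3, with $\sigma_p=0$ for the original bits. We start it from $Z_p(0)=s_p^0$ and $Z_a(0)=\omega_a\cdot s^0$.

**Theorem 4.2.** *There is $\epsilon_0>0$, independent of $n$, such that every $\epsilon_0$-trajectory of (4.1) with these initial values satisfies $\|Z\|\le1/8$ for large times if $n\in\mathcal A$, and $\|Z\|\ge1/2$ at all times if $n\notin\mathcal A$.*

*Proof.* The defect $E_a=Z_a-\omega_a\cdot(Z_p)$ starts at zero and satisfies $|E_a'+E_a|\le(1+\sqrt d)\epsilon_0$. Hence $|E_a|\le(1+\sqrt d)\epsilon_0$.

For small $\epsilon_0$, the original bits therefore satisfy the inequality of Lemma 4.1 as long as they lie in $[-1,2]$. Since $0\le F_p\le1$, that inequality keeps them in $[-\gamma,1+\gamma]$, so the lemma applies for all time. If $n\in\mathcal A$, the hidden units are eventually bounded by $2\gamma\sqrt d+(1+\sqrt d)\epsilon_0\le1/8$. □

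**4.3. Proof of Theorem 2.1.** The initial value of (4.1) is linear in $s^0$. It is thus a fixed finitely supported vector, plus the shifts by $1,\dots,n$ of a second such vector. In particular, it is bounded by some $L_0$ independent of $n$.

Apply Theorem 3.5 to this network, with $\epsilon_0<1/16$ as in Theorem 4.2. The function $\sum_pZ_p^0H_p$ then has the form $h_0+\sum_{i=1}^nh_1(\cdot-2\pi ie_1)$ for two profiles $h_0,h_1$. The supports of the translates have bounded overlap. After halving $\rho$, we may therefore replace $h_0$ and $h_1$ by uniformly close piecewise linear profiles with rational data.

By Theorem 3.5, $U$ is locally exponentially stable, and all data (2.5) give global bounded solutions. If $n\in\mathcal A$, Theorems 4.2 and 3.5 give exponential decay. If $n\notin\mathcal A$, then (3.18) gives

$$\|u(t)\|\ge\|\langle u_3(t)\rangle\|=\varepsilon\lambda\|Y(t)\|\ge\varepsilon\lambda/4\qquad(t\ge t_*).$$

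This completes the proof. □

## 5. Concluding remarks

Quadratization of a prescribed stress turns a steadily forced viscous fluid into a medium with freely chosen switching elements. We have used it to simulate an arbitrary Turing machine in the velocity field, and to show that relaminarization is undecidable for a single rational flow in flat three-dimensional space. Consequently, no sound method with mechanically checkable certificates can settle the fate of every disturbance of that flow.

The result has definite limits. The tape uses one unbounded direction, and the stability and robustness statements concern disturbances in the symmetry class $\mathcal X_\lambda$. The force is specially designed, and we have not estimated its size. Since it supplies energy at all times, nothing is claimed about the unforced machines envisaged in [20].
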